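\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\rl}{\mathsf{Q}}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\tC}{\widetilde{\mathscr{C}}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\oA}{\overline{\mathscr{A}}}
\newcommand{\oU}{\overline{\mathscr{U}}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cT}{\mathcal{T}}
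\newcommand{\cR}{\mathcal{R}}
\newcommand{\dM}{\mathsf{M}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Jex}{J^{\mathrm{ex}}}
\newcommand{\Jfr}{J^{\mathrm{fr}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gmod}{\text{-}\mathrm{gmod}}
\newcommand{\epito}{\twoheadrightarrow}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Monoidal categorification of strata of flag manifolds]
{Monoidal categorification of strata of flag manifolds in symmetrizable type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a quiver Hecke algebra of any symmetrizable Kac--Moody type over any
field, and let $v\le w$ be Weyl group elements. We prove that the localization
$\tC_{w,v}$ of the category $\cC_{w,v}$ of Kashiwara--Kim--Oh--Park is a monoidal
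categorification of a quantum cluster algebra. For $v=\id$ no localization is
needed, so the theorem of Kang--Kashiwara--Kim--Oh extends to non-symmetric $R$.
At $q=1$, the coordinate ring of every Kac--Moody open Richardson variety is a
cluster algebra. Before localization, the Grothendieck ring of $\cC_{w,v}$ is always
the upper quantum cluster algebra. We show that in type $D_4$ it need not be
generated by real simple modules, which disproves a recent conjecture of
Kashiwara--Kim--Oh--Park.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A \emph{quantum cluster algebra} is generated by cluster variables, which are
produced from one seed by iterated mutation. A \emph{monoidal categorification}
of it (\cite{HL10}, in the form of \cite{KKKO18}) is an abelian monoidal category
whose Grothendieck ring is the algebra, and in which every cluster monomial is the
class of a real simple object up to a power of $q^{1/2}$.

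Let $\g$ be a symmetrizable Kac--Moody algebra and let $v\le w$ be elements of its
Weyl group. The quantum unipotent coordinate ring $A_q(\n(w))$ is a quantum cluster
algebra (\cite{GLS13a,GY21}). For the \emph{open Richardson variety} $\cR_{w,v}$,
Leclerc (\cite{Lec16}) found a cluster subalgebra of $\C[\cR_{w,v}]$ in finite $ADE$
type. The ring $\C[\cR_{w,v}]$ is now known to be a cluster algebra in finite type
(\cite{CGGLSS25,GLSB26}). In Kac--Moody type, Bao and Ye (\cite{BY25}), extending
\cite{Men22,CK22}, proved that it is an \emph{upper} cluster algebra.

Let $R$ be a \emph{quiver Hecke algebra} attached to $\g$ (\cite{KL09,KL11,R08}).
Kashiwara, Kim, Oh and Park (\cite{KKOP18}) introduced a monoidal category
$\cC_{w,v}$ of graded $R$-modules. Their main theorem identifies its Grothendieck
ring with a $q$-deformation $A_{w,v}$ of Leclerc's doubly-invariant algebra, and they
expected the category to be a monoidal categorification. In \cite{KKOP23} they
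inverted the \emph{determinantial modules} $\dM(w\La_i,v\La_i)$ and restated this
expectation for the resulting category $\tC_{w,v}$.

The known cases concern \emph{symmetric} $R$. The case $v=\id$ is the theorem of
Kang, Kashiwara, Kim and Oh (\cite{KKKO18}). Bi (\cite{Bi24,Bi26}) showed that
$A_{w,v}$ contains a cluster algebra whose cluster monomials are simple, and that
$\tC_{w,v}$ is a monoidal categorification in finite $ADE$ type. In \cite{KKOP26}
it is proved that $\oA\subset A_{w,v}\subset\oU$, where $\oA$ and $\oU$ are the
ordinary and upper quantum cluster algebras with frozen variables not inverted,
and it is conjectured that $\oA=\oU$.

For non-symmetric $R$, even the case $v=\id$ has been open, as far as we know.
The method of \cite{KKKO18} needs affinizations of simple modules, and these are
not known to exist in general. The initial cluster was treated in \cite{KKOP24}.
Cluster monomials are known to lie in the upper global basis (\cite{Qin20,Mc21}),
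but that basis can differ from the basis of simple modules.

In this paper, $R$ is \emph{arbitrary}: there is no condition on the symmetrizable
Cartan matrix, the parameters or the base field. For all $v\le w$ we construct a
mutation class of quantum seeds whose cluster monomials are classes of real simple
modules in $\cC_{w,v}$, and we prove (Theorem~\ref{thm:main}) that over
$\Z[q^{\pm1/2}]$
\[
K(\cC_{w,v})=\oU,\qquad K(\tC_{w,v})=\cA=\cU .
\]
Here $\cA$ and $\cU$ have their frozen variables inverted. Thus $\tC_{w,v}$ is always
a monoidal categorification. To generate the ring by cluster variables, it suffices
to invert the $\dM(w\La_i,v\La_i)$ with $vs_i<v$. One cluster consists of the prime
factors of the modules $\dM(w_{\le k}\La_{i_k},v_{\le k}\La_{i_k})$ of \cite{KKOP18};
for symmetric $R$ this is the cluster of \cite{KKOP26}. At $q=1$ we obtain that
$\C[\cR_{w,v}]$ is a cluster algebra in every symmetrizable Kac--Moody type
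(Corollary~\ref{cor:geom}).

The localization cannot be omitted. We give a pair $v\le w$ in type $D_4$ for which
$K(\cC_{w,v})$ is not generated by classes of real simple modules
(Theorem~\ref{thm:D4}). Hence the conjecture $\oA=\oU$ of \cite{KKOP26} is false.

The proof has two parts. The first is a criterion for a rigid monoidal category
to be a monoidal categorification (Theorem~\ref{thm:criterion}), in which duality
replaces $R$-matrices and affinizations. It applies to $\tC_w$ by the rigidity
theorem of \cite{KKOP21,KKOP23}. The use of the twist automorphism to control both
ends of a Laurent expansion follows Qin's work on triangular bases (\cite{Qin20}).
The relation between duality and the twist of \cite{KO21} is pointed out in
\cite{KKOP21}; see also \cite{CW19}. Pointedness of simple modules was obtained
from $R$-matrices in \cite{KK19,KKOP24}.

The second part descends from $\cC_w$ to $\cC_{w,v}$ by taking leading terms, an
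analogue of the torsion functors in \cite{Lec16}. As in \cite{Men22,BY25,KKOP26},
the seeds arise by freezing and deleting variables. We need a form of Qin's theorem
on freezing operators (\cite{Qin24}; see also \cite{CL20}) for whole clusters, and
we include a short proof. A related statement on maximal divided powers is
\cite[Lemma 7.5]{FL26}. Generation by cluster variables then follows from a
homomorphism $K(\cC_w)\to K(\tC_{w,v})$ which is the identity on $K(\cC_{w,v})$ and
sends each cluster variable to zero or to a localized cluster monomial.
We do not construct affinizations, and for non-symmetric $\g$ we do not compare
our seeds with those of \cite{BY25}.

Section~\ref{sec:prelim} states the results that we quote. Section~\ref{sec:rigid}
proves the criterion and applies it to $\cC_w$. Section~\ref{sec:lead} studies
leading terms and shows that determinantial modules give cluster monomials. The main
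theorem is proved in Section~\ref{sec:main}, and the counterexample is in
Section~\ref{sec:D4}.

\section{Preliminaries}\label{sec:prelim}

Put $\bA=\Z[q^{\pm1/2}]$. We write $f\doteq f'$ if $f$ and $f'$ differ by a power
of $q^{1/2}$, and say that they \emph{$q$-commute} if $ff'\doteq f'f$. Monomials and
classes of simple objects are understood up to $\doteq$.

\subsection{Quantum cluster algebras}

A \emph{quantum seed} $\bt$ (\cite{BZ05}) has a finite index set
$J=\Jex\sqcup\Jfr$, a quantum torus
\[
\cT(\bt)=\bigoplus_{a\in\Z^J}\bA x^a,\qquad x^ax^{a'}=q^{\omega(a,a')/2}x^{a+a'},
\]
where $\omega$ is an integral skew-symmetric form, and vectors
$b_k=(b_{jk})_{j\in J}\in\Z^J$ for $k\in\Jex$ such that
\begin{equation}\label{eq:compat}
\omega(a,b_k)=d_ka_k\qquad(a\in\Z^J).
\end{equation}
The $d_k$ are non-zero integers of one sign. The variables of $\bt$ are
$x_j=x^{\be_j}$, where $(\be_j)$ is the standard basis. The mutation $\mu_k\bt$
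mutates the matrix $(b_{jk})$ and replaces $x_k$ by
\[
x_k'=x^{-\be_k+[-b_k]_+}+x^{-\be_k+[b_k]_+}.
\]
Changing the signs of all the $b_k$ changes no cluster, so we allow either sign.
A Laurent monomial $x^a$ is a \emph{cluster monomial} if all $a_j\ge0$, and a
\emph{localized cluster monomial} if $a_j\ge0$ for $j\in\Jex$.

For a mutation class $\Sigma$, let $\oA$ be the $\bA$-algebra generated by all
variables, let $\cA$ be its localization at the frozen ones, and put
$\cU=\bigcap_{\bt\in\Sigma}\cT(\bt)$. We indicate the class, or one of its seeds, in
parentheses when needed. Let $\cT_k\subset\cT(\bt)$ be the torus in the $x_j$ with
$j\ne k$. By \cite[\S5]{BZ05}, we have $\cA\subset\cU$ and
\begin{gather}
\cU=\cT(\bt)\cap\bigcap_{k\in\Jex}\cT(\mu_k\bt),\label{eq:star}\\
\cT(\bt)\cap\cT(\mu_k\bt)=\bigoplus_{m\ge0}\cT_k\,x_k^m\ \oplus\
\bigoplus_{m>0}\cT_k\,(x_k')^m .\label{eq:two}
\end{gather}
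By \eqref{eq:two}, the least exponent of a frozen variable in $f\in\cU$ does not
depend on the seed. Let $\oU\subset\cU$ be the subalgebra of elements with no negative
frozen exponent.

For $F\subset\Jex$, let $\bt^F$ be the seed obtained by declaring $F$ frozen. A
\emph{subseed} of $\bt$ is obtained from some $\bt^F$ by deleting frozen indices
whose rows in the matrix of $\bt^F$ vanish.

The set of exponents occurring in $f\in\cT(\bt)$ is denoted by $\supp f$. Its convex
hull is the Newton polytope of $f$. Newton polytopes add under multiplication.

\begin{lem}\label{lem:basic}
Let $f\in\cU$, $k\in\Jex$ and $m>0$.
\begin{enumerate}[\rm(i)]
\item If $a_k=-m$ for some $a\in\supp f$, then the Newton polytope of $f$ contains a
translate of the segment $[0,mb_k]$. Hence a Laurent monomial in $\cU$ is a localized
cluster monomial, and one in $\oU$ is a cluster monomial.
\item If $\supp f\subset\{g,g+b_k,\dots,g+mb_k\}$ with $g_k=-m$, then
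$f\in\bA\,x^h(x_k')^m$, where $h=g+m\be_k-m[-b_k]_+$.
\item We have $\oU(\bt^F)\subset\oU(\bt)$ for every $F\subset\Jex$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:two}, the part of $f$ with $k$-th exponent $-m$ is $f_0(x_k')^m$ with
$f_0\in\cT_k$. The Newton polytope of $(x_k')^m$ is
$-m\be_k+m[-b_k]_++[0,mb_k]$. This gives (i) and (ii). An element of $\cT(\bt)$
which is polynomial in $x_k$ lies in $\cT(\mu_k\bt)$, so (iii) follows from
\eqref{eq:star}.
\end{proof}

The $b_k$ are linearly independent by \eqref{eq:compat}. Write $a\le a'$ if
$a'-a\in\sum_k\Z_{\ge0}b_k$. An element $f\in\cT(\bt)$ is \emph{pointed} of degree
$\deg_\bt f=g$ if $g$ is the least element of $\supp f$ and its coefficient is a power
of $q^{1/2}$. Products of pointed elements are pointed, and degrees add. If finitely
many pointed elements $f_\nu$ have distinct degrees and $0\ne c_\nu\in\bA$, then
\begin{equation}\label{eq:min}
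\min\supp\sum_\nu c_\nu f_\nu=\min\{\deg f_\nu\}_\nu ,
\end{equation}
where $\min$ denotes the set of minimal elements.

We quote the standard properties of $g$-vectors and $c$-vectors. They follow from
sign coherence (\cite{GHKK18}) by \cite{FZ07,NZ12}, and pass to the quantum case by
\cite{Tr11}.

\begin{prop}\label{prop:g}
Let $\bs,\bt\in\Sigma$.
\begin{enumerate}[\rm(i)]
\item The variables of $\bt$ are pointed with respect to $\bs$. Their degrees are the
columns of a matrix $G\in GL(\Z^J)$.
\item We have $Gb_k(\bt)=\sum_{l\in\Jex}c_{lk}b_l(\bs)$, where $(c_{lk})$ is invertible
over $\Z$ and no column has entries of both signs.
\item If a cluster variable has degree $g$ with respect to $\bt$ and $g_k\le0$, then
its degree with respect to $\mu_k\bt$ is $g-2g_k\be_k+g_k[-b_k(\bt)]_+$.
\end{enumerate}
\end{prop}

Comparing least terms in the commutation relations gives
$\omega_\bs(Ga,Ga')=\omega_\bt(a,a')$. Hence
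\begin{equation}\label{eq:dual}
\sum_{l\in\Jex}c_{lk}\,d_l(\bs)\,G_{lj}=d_k(\bt)\,\delta_{jk}
\qquad(j\in J,\ k\in\Jex).
\end{equation}

\subsection{Quiver Hecke algebras}

We use the conventions of \cite{KKOP18}. We have simple roots $\al_i$ and fundamental
weights $\La_i$ for $i\in I$, the sets $\Delta_\pm$ of positive and negative roots,
and the cones $\rl_\pm$ in the root lattice. Let $R$ be any quiver Hecke algebra for
$\g$. The category $R\gmod$ of finite-dimensional graded modules is monoidal under
the convolution $\circ$. An $R(\beta)$-module has weight $-\beta$. A simple module
$S$ is \emph{real} if $S\circ S$ is simple. It is \emph{prime} if it has non-zero
weight and is not a convolution of two modules of non-zero weights.

Write $K(-)=\bA\otimes_{\Z[q^{\pm1}]}K_0(-)$ and $A=K(R\gmod)$. This is a domain,
and the simple modules give an $\bA$-basis. \emph{Homogeneous} refers to weights
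unless another grading is named. For $\gamma\in\rl_+$ define
$\rr_\gamma\colon A\to A\otimes A$ by $\rr_\gamma[M]=[\Res_{\beta-\gamma,\gamma}M]$
for an $R(\beta)$-module $M$. The sum $\rr=\sum_\gamma\rr_\gamma$ is coassociative,
and it is multiplicative for the product
\[
(a\otimes b)(c\otimes d)=q^{-(\wt b,\wt c)}ac\otimes bd
\]
(\cite{KL09,KL11}).

The subcategory $\cC_w$ consists of the $M$ such that $\Res_{\gamma,\gamma'}M\ne0$
implies $\gamma\in w\rl_-$. The subcategory $\cC_{*,v}$ consists of those for which it
implies $\gamma'\in v\rl_+$. Put $\cC_{w,v}=\cC_w\cap\cC_{*,v}$, and
\[
A_w=K(\cC_w),\qquad A_{*,v}=K(\cC_{*,v}),\qquad A_{w,v}=K(\cC_{w,v}).
\]
Each is a subalgebra spanned by part of the basis of simple modules. By definition,
$\rr(A_w)\subset A_w\otimes A$ and $\rr(A_{*,v})\subset A\otimes A_{*,v}$. By
\cite[Theorem 2.20]{KKOP18}, for $x\in A$ we have
\begin{equation}\label{eq:member}
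\begin{aligned}
x\in A_{*,v}&\iff\rr_\gamma x=0\text{ for all }\gamma\notin v\rl_+\\
&\iff\rr_\gamma x=0\text{ for all }\gamma\in\Delta_+\cap v\Delta_- .
\end{aligned}
\end{equation}
Likewise, $M\in\cC_w$ if and only if $\Res_{\gamma,\gamma'}M=0$ for all
$\gamma\in\Delta_+\cap w\Delta_+$ and all $\gamma'$.

Let $\La$ be dominant. For $\lambda,\mu$ in its orbit, write $\lambda\preceq\mu$ if
$\lambda=u_1\La$ and $\mu=u_2\La$ with $u_2\le u_1$. In that case there is a simple
\emph{determinantial module} $\dM(\lambda,\mu)$ of weight $\lambda-\mu$
(\cite[\S4]{KKOP18}). Its class $D(\lambda,\mu)$ is the matrix coefficient of
$U_q^+(\g)$ between the extremal vectors of weights $\lambda$ and $\mu$ in the
irreducible module $V(\La)$. Since $\rr$ is dual to the multiplication of
$U_q^+(\g)$, we have $\rr_\gamma D(\lambda,\mu)=0$ unless $\mu-\gamma$ is a weight of
$V(\La)$. Since extremal weight spaces are lines,
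\begin{equation}\label{eq:resD}
\rr_{\mu-\nu}D(\lambda,\mu)=D(\lambda,\nu)\otimes D(\nu,\mu)
\qquad(\lambda\preceq\nu\preceq\mu).
\end{equation}
Frobenius reciprocity then gives an epimorphism
(cf.\ \cite[Proposition 4.6]{KKOP18})
\begin{equation}\label{eq:epi}
\dM(\lambda,\nu)\circ\dM(\nu,\mu)\epito\dM(\lambda,\mu).
\end{equation}
Up to $\doteq$, the minor $D(w\La,v\La)$ is multiplicative in $\La$
(\cite[Proposition 4.2]{KKOP18}).

Fix a reduced expression $w=s_{i_1}\cdots s_{i_\ell}$ and put
$w_{\le k}=s_{i_1}\cdots s_{i_k}$. We may assume that $I=\{i_1,\dots,i_\ell\}$.
For $v\le w$, put $v_{\le0}=\id$ and $v_{\ge k}=v_{\le k-1}^{-1}v$, and define
\[
v_{\le k}=\begin{cases}
v_{\le k-1}s_{i_k}&\text{if }s_{i_k}v_{\ge k}<v_{\ge k},\\
v_{\le k-1}&\text{otherwise.}\end{cases}
\]
This selects a subword of $(i_1,\dots,i_\ell)$ which is a reduced expression of
$v=v_{\le\ell}$. By \cite[Proposition 4.8]{KKOP18},
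\begin{equation}\label{eq:inC}
D(w_{\le k}\La,v_{\le k}\La)\in A_{w,v}\qquad(0\le k\le\ell).
\end{equation}

\subsection{Quantum unipotent coordinate rings and localizations}

Put $E_k=D(w_{\le k}\La_{i_k},w_{\le k-1}\La_{i_k})$. The ordered monomials in
$E_1,\dots,E_\ell$ form an $\bA$-basis of $A_w$, by
\cite[Propositions 2.15, 2.18, Corollary 4.7]{KKOP18}. So $A_w$ is the integral form
of $A_q(\n(w))$. Order $\Z^\ell$ by the last coordinate at which two vectors differ;
this is the \emph{reverse lexicographic order}. For $0\ne f\in A_w$, let $\nu(f)$ be
the largest exponent of $f$ in this basis. Let $k^+$ be the least $j>k$ with
$i_j=i_k$, when there is one.

\begin{thm}[{\cite[Theorems A, B, \S3, \S7]{GY21}}]\label{thm:GY}
There is a quantum seed $\bt_w$ with variables
$x_k\doteq D(w_{\le k}\La_{i_k},\La_{i_k})$, $1\le k\le\ell$, whose mutation class
$\Sigma_w$ has the following properties.
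\begin{enumerate}[\rm(i)]
\item $A_w=\oA(\Sigma_w)=\oU(\Sigma_w)$.
\item The frozen variables are the $D(w\La_i,\La_i)$. For $k\in\Jex$ we have
$b_{k^+,k}=-1$, and $b_{jk}=0$ for $j>k^+$.
\item Each $E_k$ is a variable of some seed in $\Sigma_w$. The elements
$D(w\La_{i_k},w_{\le k}\La_{i_k})$, $k\in\Jex$, are the exchangeable variables of
one seed in $\Sigma_w$.
\item The map $\nu$ is additive on products, and
\[
\nu\bigl(D(w_{\le b}\La_i,w_{\le a}\La_i)\bigr)=\sum_{a<j\le b,\ i_j=i}\be_j .
\]
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[\S\S4--5]{KKOP21}, \cite[\S\S3--4]{KKOP23}}]\label{thm:loc}
Let $v\le w$.
\begin{enumerate}[\rm(i)]
\item There are an abelian monoidal category $\tC_{w,v}$ with objects of finite length
and an exact monoidal functor $\cC_{w,v}\to\tC_{w,v}$ which sends simple objects to
simple objects and makes the $\dM(w\La_i,v\La_i)$ invertible. The ring
$K(\tC_{w,v})$ is the localization of $A_{w,v}$ at the $D(w\La_i,v\La_i)$.
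\item The category $\tC_w=\tC_{w,\id}$ is rigid.
\item For dominant $\La$ and homogeneous $y\in A_w$,
\[
D(w\La,\La)\,y=q^{(w\La+\La,\wt y)}\,y\,D(w\La,\La).
\]
\end{enumerate}
\end{thm}

\section{Categorification by rigid categories}\label{sec:rigid}

\subsection{Duality and mutation}

Let $\cC$ be a rigid abelian monoidal category with a grading shift $q$, in which
every object has finite length. Assume that $K(\cC)=\cU(\Sigma)$ for a mutation class
$\Sigma$. The simple objects up to shift then give an $\bA$-basis of $\cU$.

Let $\cD X$ be the dual of $X$ with evaluation $\cD X\otimes X\to\mathbf 1$. Then
\begin{equation}\label{eq:adj}
\begin{aligned}
\Hom(S\otimes X,Y)&\simeq\Hom(S,Y\otimes\cD X),\\
\Hom(Y,X\otimes S)&\simeq\Hom(\cD X\otimes Y,S).
\end{aligned}
\end{equation}
The functor $\cD$ is an anti-equivalence. It permutes the simple objects and induces
a ring anti-automorphism $\eta$ of $\cU$ with $\eta(q^{1/2})=q^{-1/2}$.

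\begin{df}
A seed $\bt\in\Sigma$ is \emph{monoidal} if each of its localized cluster monomials
is the class of a simple object. It is \emph{reversible} if the following hold.
\begin{enumerate}[\rm(a)]
\item We have $\eta(x_j)\doteq x_j^{-1}$ for $j\in\Jfr$. There is a seed
$\bt^\vee\in\Sigma$, with $\Jex$ suitably relabelled, such that for $j\in\Jex$ the
element $\eta(x_j)$ is $x_j(\bt^\vee)$ times a frozen Laurent monomial.
\item We have $\deg_\bt\eta(x_j)=-\be_j$ for all $j$.
\end{enumerate}
\end{df}

\begin{lem}\label{lem:rev}
If $\bt$ is reversible, then so is $\bt'=\mu_k\bt$.
\end{lem}
\begin{proof}
By (a), $\eta$ extends to an anti-isomorphism $\cT(\bt)\to\cT(\bt^\vee)$. It sends the
monomial with exponent $a$ to the monomial with exponent $Ha$, where $H$ is linear and
$(Ha)_j=a_j$ for $j\in\Jex$. Let $G$ and $(c_{lj})$ be the matrices of $\bt^\vee$
with respect to $\bt$ from Proposition~\ref{prop:g}. By (b) we have $GH=-1$, so
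$G_{lj}=-\delta_{lj}$ for $l,j\in\Jex$. By \eqref{eq:dual}, $(c_{lj})$ is diagonal with
negative entries. As it is invertible, it equals $-1$. Thus
$Gb_k(\bt^\vee)=-b_k=GHb_k$, and $Hb_k=b_k(\bt^\vee)$.

It follows that $\eta(x_k')\in\cU$ is a sum of two Laurent monomials of $\bt^\vee$,
with exponents $g=H(-\be_k+[-b_k]_+)$ and $g+b_k(\bt^\vee)$. The exchangeable
coordinates of $g$ are those of $-\be_k+[-b_k(\bt^\vee)]_+$. By
Lemma~\ref{lem:basic}(ii), $\eta(x_k')$ is the new variable of $\mu_k\bt^\vee$ times a
frozen Laurent monomial. This proves (a) for $\bt'$.

Proposition~\ref{prop:g}(iii) gives
\[
\deg_{\bt'}\eta(x_j)=-\be_j\quad(j\ne k),\qquad
\deg_{\bt'}\eta(x_k)=\be_k-[-b_k]_+ .
\]
Hence $\eta(x_kx_k')$ is a sum of two pointed elements of $\cT(\bt')$, of degrees
$-[-b_k]_+$ and $-[b_k]_+=-[-b_k]_++b_k(\bt')$. Its degree is therefore $-[-b_k]_+$,
and $\deg_{\bt'}\eta(x_k')=-\be_k$.
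\end{proof}

\begin{lem}\label{lem:pointed}
Let $\bt$ be monoidal and reversible, and expand all classes in $\cT(\bt)$.
\begin{enumerate}[\rm(i)]
\item The class of every object has coefficients in $\Z_{\ge0}[q^{\pm1/2}]$.
\item Let $S,X,Y$ be simple, with $[X]\doteq x^a$ and $[Y]\doteq x^{a+g}$. If $Y$ is a
quotient of $S\otimes X$ or a subobject of $X\otimes S$, then $[S]$ is pointed of
degree $g$.
\item The class of every simple object is pointed, and its degree determines the
object up to shift.
\item Suppose that $f\in\cU$ is supported in $\{a\mid g\le a\le h\}$. Then so is every
simple class which occurs in $f$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We argue as in \cite[Proposition 2.2]{HL10}. Given $N$, take a simple $X$ with
$[X]\doteq x^a$ and all $a_j$ large. Then $[N\otimes X]$ is a combination of cluster
monomials of $\bt$. These are distinct members of the basis of simple classes, so
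the coefficients are graded composition multiplicities. We also see that every
composition factor of $N\otimes X$ gives a cluster monomial of $\bt$.

(ii) By (i), $g\in\supp[S]$. By \eqref{eq:adj}, $S$ is a composition factor of
$Y\otimes\cD X$ or of $\cD X\otimes Y$. Both have pointed class of degree
$(a+g)-a=g$. By (i), the coefficients of $[S]$ are bounded by those of this class.

(iii) Let $S$ be simple and take $X$ as in (i). The object $S\otimes X$ is non-zero
because $\cU$ is a domain. Applying (ii) to a simple quotient $Y$ shows that $[S]$ is
pointed, say of degree $g$, and that $S$ embeds in $Y\otimes\cD X$. Let $S'$ be simple
of the same degree. We may use the same $X$ for $S'$, and then a shift of $S'$ embeds
in the same object $Y\otimes\cD X$. The coefficient of $x^g$ in its class is a single
power of $q^{1/2}$. By (i), $S'$ must be a shift of $S$.

(iv) By (iii) and \eqref{eq:min}, every simple class occurring in $f$ has degree
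$\ge g$. This is the lower bound. For the upper bound, we claim that
\begin{equation}\label{eq:minmax}
\min\supp\eta(z)=-\max\supp z\qquad(0\ne z\in\cU).
\end{equation}
Take $a$ large and write $zx^a=\sum_{m\in\supp z}c_mx^{m+a}$. Then
\[
\eta(x^a)\eta(z)=\sum_m\eta(c_m)\eta(x^{m+a}).
\]
Here $\eta(x^a)$ and $\eta(x^{m+a})$ are pointed, of degrees $-a$ and $-m-a$. By
\eqref{eq:min}, the minimal exponents on the left are $-a+\min\supp\eta(z)$, and those
on the right are $-a-\max\supp z$. This proves \eqref{eq:minmax}.

Thus all exponents of $z$ are $\le h$ if and only if all exponents of $\eta(z)$ are
$\ge-h$. Since $\eta$ permutes the simple classes, the upper bound for $f$ follows from
the lower bound for $\eta(f)$.
\end{proof}

\begin{thm}\label{thm:criterion}
If one seed of $\Sigma$ is monoidal and reversible, then every seed is. Moreover, let
$M_k$, $M_k'$ and $Y_\pm$ be simple objects with classes $x_k$, $x_k'$ and
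$x^{[\pm b_k]_+}$ for some seed. Up to grading shifts, there are non-split exact
sequences
\begin{equation}\label{eq:ses}
\begin{gathered}
0\to Y_+\to M_k'\otimes M_k\to Y_-\to0,\\
0\to Y_-\to M_k\otimes M_k'\to Y_+\to0 .
\end{gathered}
\end{equation}
\end{thm}
\begin{proof}
Let $\bt$ be monoidal and reversible. By Lemma~\ref{lem:rev}, it suffices to show that
$\mu_k\bt$ is monoidal. Let $z$ be a localized cluster monomial of $\mu_k\bt$ in which
$x_k'$ has exponent $m>0$. In $\cT(\bt)$ it is supported in an interval
\[
\{a\mid g\le a\le g+mb_k\}=\{g,g+b_k,\dots,g+mb_k\},\qquad g_k=-m .
\]
Let $[S]$ be a simple class occurring in $z$. By Lemma~\ref{lem:pointed}(iv), it is
supported in the same interval. By Lemma~\ref{lem:basic}(ii), it is a scalar multiple
of $z$. Both are pointed, so $[S]\doteq z$.

The two products in \eqref{eq:ses} have composition factors $Y_+$ and $Y_-$. We have
$\deg x_k+\deg x_k'=[-b_k]_+$. By Lemma~\ref{lem:pointed}(ii), $Y_+$ is neither a
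quotient of the first product nor a subobject of the second.
\end{proof}

\subsection{Categories $\cC_w$}

\begin{thm}\label{thm:Cw}
For every quiver Hecke algebra $R$, the category $\cC_w$ is a monoidal
categorification of $A_w=\oA(\Sigma_w)$. The sequences \eqref{eq:ses} exist in
$\cC_w$. In every seed, the class of every module in $\cC_w$ has coefficients in
$\Z_{\ge0}[q^{\pm1/2}]$.
\end{thm}
\begin{proof}
By Theorems~\ref{thm:GY} and~\ref{thm:loc}, the category $\tC_w$ is rigid and
$K(\tC_w)=\cU(\Sigma_w)$. We check that $\bt_w$ is monoidal and reversible.

Theorem~\ref{thm:loc}(i) for the pair $(w_{\le k},\id)$ shows that convolution with
$\dM(w_{\le k}\La_{i_k},\La_{i_k})$ preserves simplicity in $\cC_{w_{\le k}}$. Since
$\cC_{w_{\le k-1}}\subset\cC_{w_{\le k}}$, induction on $k$ shows that the cluster
monomials of $\bt_w$ are simple classes. So $\bt_w$ is monoidal.

The frozen objects are invertible, so $\eta$ inverts their classes. Let $k\in\Jex$,
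put $i=i_k$, and let $k'$ be the last index with $i_{k'}=i$. The epimorphism
\[
\dM(w\La_i,w_{\le k}\La_i)\circ\dM(w_{\le k}\La_i,\La_i)\epito\dM(w\La_i,\La_i)
\]
and \eqref{eq:adj} give a non-zero morphism
\[
\dM(w\La_i,w_{\le k}\La_i)\to\dM(w\La_i,\La_i)\otimes\cD\dM(w_{\le k}\La_i,\La_i)
\]
between simple objects of $\tC_w$. Hence $\eta(x_k)\doteq x_{k'}^{-1}f$, where
$f=D(w\La_i,w_{\le k}\La_i)$. Condition (a) follows from Theorem~\ref{thm:GY}(iii).

By Theorem~\ref{thm:GY}(iv), $\nu(x^a)=Pa$ for a unitriangular matrix $P$ which
preserves the reverse lexicographic order. After clearing denominators, we see that
the largest element of $\supp f$ for this order is $P^{-1}\nu(f)=\be_{k'}-\be_k$. Every
$b_j$ is negative for this order by Theorem~\ref{thm:GY}(ii). As $f$ is pointed, it
follows that $\deg f=\be_{k'}-\be_k$. This is condition (b).

By Theorem~\ref{thm:criterion}, every cluster monomial is a simple class in $\tC_w$.
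It lies in $A_w$, whose basis of simple classes is part of that of $K(\tC_w)$. So it is
the class of a simple module in $\cC_w$. This module is real because the square of a
cluster monomial is a cluster monomial. The other assertions follow from
Theorem~\ref{thm:criterion} and Lemma~\ref{lem:pointed}(i), since localization is exact
and preserves simplicity.
\end{proof}

In particular, the variables of $\Sigma_w$ are homogeneous. Each of its tori is
therefore graded by weight, with $\wt x^{b_k}=0$.

\section{Leading terms}\label{sec:lead}

\subsection{Lowest components of clusters}

Let $\bs$ be a seed in a mutation class $\Sigma$. Let $\xi\colon\Z^J\to\Z$ be a linear
form such that the numbers $\xi(b_k)$ are all $\ge0$ or all $\le0$. Put
\[
F=\{k\in\Jex\mid\xi(b_k)\ne0\}.
\]
The form $\xi$ grades $\cT(\bs)$. We write $f=\sum_rf_r$ for the decomposition into
$\xi$-components, and $f_{\min}$ for the lowest non-zero component. Note that
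$(ff')_{\min}=f_{\min}f'_{\min}$. Part (ii) below is the form of Qin's freezing theorem
(\cite{Qin24}) that we need.

\begin{prop}\label{prop:freeze}\leavevmode
\begin{enumerate}[\rm(i)]
\item Let $z$ be a cluster monomial of $\bs$ in which every $x_k$ with $k\in F$ occurs.
If $f\in\oU$, then $f_rz^N\in\oU$ for all $r$ and all large $N$.
\item For every $\bt\in\Sigma$ there is a seed $\bs_1$, obtained from $\bs$ by
mutations outside $F$, such that the $x_j(\bt)_{\min}$ are Laurent monomials of
$\bs_1$ whose exponents form a basis of $\Z^J$.
\end{enumerate}
\end{prop}
\begin{proof}
After changing the signs of the $b_k$ if necessary, we have $\xi(b_k)\ge0$.
Mutation at $l\notin F$ produces a $\xi$-homogeneous variable. It also preserves the
$\xi$-degrees of the $x^{b_k}$, because the corresponding matrix $G$ sends
$b_k(\mu_l\bs)$ into $b_k+\Z b_l$. So every seed reached by such mutations carries a
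grading of the same kind, with the same $F$, and these gradings agree on
intersections of the tori. In particular, the $\xi$-components of an element of $\cU$
lie in $\cU(\bs^F)$. Now (i) follows from Lemma~\ref{lem:basic}(iii).

We prove (ii) by induction along mutations of $\bt$, starting from $\bt=\bs$. The
least term of a pointed element belongs to its lowest component. Hence, once the
$x_j(\bt)_{\min}$ are Laurent monomials of $\bs_1$, their exponents are the columns of
the matrix $G$ of $\bt$ with respect to $\bs_1$, and they form a basis. Suppose that
this holds. Lemma~\ref{lem:basic}(i) for $\cU(\bs^F)$ gives
\begin{equation}\label{eq:Gpos}
G_{lj}\ge0\qquad(l\in\Jex\setminus F,\ j\in J).
\end{equation}

Let $x_k'$ be the new variable of $\mu_k\bt$. Write $x_k(\bt)x_k'=y_++y_-$, where the
$y_\pm$ are monomials in the $x_j(\bt)$ with $j\ne k$. The exponents of
$(y_+)_{\min}$ and $(y_-)_{\min}$ differ by $\sum_lc_{lk}b_l(\bs_1)$. If their
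$\xi$-degrees are different, then $(x_k')_{\min}$ is a Laurent monomial of $\bs_1$, and
$\bs_1$ serves for $\mu_k\bt$.

Suppose that the $\xi$-degrees are equal. By sign coherence, $c_{lk}=0$ for $l\in F$.
By \eqref{eq:Gpos}, no two terms in the sum \eqref{eq:dual} have opposite signs.
Therefore, if $c_{lk}\ne0$, then $G_{lj}=0$ for all $j\ne k$. Since $G$ and $(c_{lk})$
are invertible over $\Z$, there is exactly one such $l$, and for it $G_{lk}=1$ and
$c_{lk}=\pm1$. So $(x_k')_{\min}$ is a sum of two Laurent monomials whose exponents
differ by $b_l(\bs_1)$ and have $l$-th coordinate $-1$. By Lemma~\ref{lem:basic}(ii)
for $\cU(\bs^F)$, it is a Laurent monomial of $\mu_l\bs_1$. The $x_j(\bt)_{\min}$ with
$j\ne k$ do not involve $x_l(\bs_1)$. Hence $\mu_l\bs_1$ serves for $\mu_k\bt$.
\end{proof}

\subsection{Restriction along a real root}\label{ss:root}

Let $u<u'=us_i\le w$, and put
\[
\beta=u\al_i,\qquad E=D(u'\La_i,u\La_i)\in A_{*,u}.
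\]
Then $\Delta_+\cap u'\Delta_-=(\Delta_+\cap u\Delta_-)\sqcup\{\beta\}$, so
$A_{w,u'}\subset A_{w,u}$.

The weight $-n\beta$ part of $A_{*,u}$ is spanned by the simple class $E^n$. To see
this, take a convex order attached to a reduced expression of $u'$ ending in $s_i$
(\cite[Proposition 1.24]{KKOP18}). The roots preceding $\beta$ are those in
$\Delta_+\cap u\Delta_-$, so none of them occurs in the cuspidal decomposition of a
simple module in $\cC_{*,u}$. If the module has weight $-n\beta$, convexity forces it
to be cuspidal, and \cite[Proposition 2.7]{KKOP18} applies.

For non-zero homogeneous $x\in A_{w,u}$, we can therefore define $n(x)\ge0$ and
$0\ne x^\circ\in A_w$ by
\[
n(x)=\max\{n\mid\rr_{n\beta}x\ne0\},\qquad
\rr_{n(x)\beta}\,x=x^\circ\otimes E^{n(x)} .
\]

\begin{lem}\label{lem:top}
Let $x,y\in A_{w,u}$ be non-zero and homogeneous.
\begin{enumerate}[\rm(i)]
\item We have $x^\circ\in A_{w,u'}$. Moreover $x\in A_{w,u'}$ if and only if $n(x)=0$,
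and then $x^\circ=x$.
\item $n(xy)=n(x)+n(y)$ and $(xy)^\circ=q^{n(x)(\beta,\wt y^\circ)}x^\circ y^\circ$.
\item If $xy=q^cyx$, then $x^\circ y^\circ=q^{c^\circ}y^\circ x^\circ$ with
\[
c^\circ=c+n(y)(\beta,\wt x)-n(x)(\beta,\wt y).
\]
\item If $x=D(\lambda,\mu)$ with $(\beta,\mu)\ge0$ and $\lambda\preceq s_\beta\mu$,
then $n(x)\beta=\mu-s_\beta\mu$ and $x^\circ\doteq D(\lambda,s_\beta\mu)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Put $n=n(x)$, and suppose that $\rr_\gamma x^\circ\ne0$ for some
$\gamma\in\Delta_+\cap u'\Delta_-$. By coassociativity, $\rr_{\gamma+n\beta}x\ne0$.
Thus $\gamma\ne\beta$ by the maximality of $n$, and $u^{-1}\gamma+n\al_i\in\rl_+$ by
\eqref{eq:member}. As $u^{-1}\gamma$ is then a negative root, it equals $-\al_i$. This
gives $\gamma=-\beta$, a contradiction. So $x^\circ\in A_{w,u'}$ by \eqref{eq:member}.
The rest follows because $n\beta\notin u'\rl_+$ for $n>0$.

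(ii) If two elements of $u\rl_+$ have sum in $\Z_{\ge0}\beta$, then both lie in
$\Z_{\ge0}\beta$. Hence $\sum_n\rr_{n\beta}$ is multiplicative on $A_{w,u}$. Now compare
top terms.

(iii) This follows from (ii) and $\wt x^\circ=\wt x+n(x)\beta$.

(iv) Write $\mu-s_\beta\mu=n_0\beta$. For $n>n_0$ we have
$(\mu-n\beta,\mu-n\beta)>(\mu,\mu)$, so $\mu-n\beta$ is not a weight of the relevant
module $V(\La)$, and $\rr_{n\beta}x=0$. For $n=n_0$ use \eqref{eq:resD}. Its second
factor is a simple class and a multiple of $E^{n_0}$.
\end{proof}

Let $u\le w$ be given with a reduced expression. Applying the maps $x\mapsto x^\circ$
along its successive prefixes gives a map $\Theta_u$ from non-zero homogeneous elements
of $A_w$ to $A_{w,u}$. It is multiplicative up to $\doteq$ and is the identity on
$A_{w,u}$. The difference
\[
\gamma_u(y)=\wt\Theta_u(y)-\wt y
\]
is a sum of roots in $\Delta_+\cap u\Delta_-$. It is zero if and only if
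$y\in A_{w,u}$.

Part (i) of the next lemma is known from \cite[\S4]{KKOP23}, where it is also obtained
by restriction.

\begin{lem}\label{lem:comm}
Let $\La$ be dominant, let $D=D(w\La,u\La)$, and let $y\in A_w$ be non-zero and
homogeneous.
\begin{enumerate}[\rm(i)]
\item If $y\in A_{w,u}$, then $Dy=q^{(w\La+u\La,\wt y)}yD$.
\item If $Dy=q^cyD$, then $c=(w\La+u\La,\wt y)+2(u\La,\gamma_u(y))$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The case $u=\id$ is Theorem~\ref{thm:loc}(iii). To pass from $u$ to $u'$, apply
Lemma~\ref{lem:top}(iii) with $n(y)=0$, $n(D)\beta=u\La-u'\La$ and
$D^\circ\doteq D(w\La,u'\La)$.

(ii) Put $\gamma=\gamma_u(y)$. Every step of $\Theta_u$ fixes $D$. By
Lemma~\ref{lem:top}(iii), $D$ and $\Theta_u(y)$ $q$-commute with exponent
$c+(\gamma,w\La-u\La)$. By (i), this exponent is $(w\La+u\La,\wt y+\gamma)$.
\end{proof}

\begin{lem}\label{lem:unique}
Put $D'=D(w\La_i,u'\La_i)$. Let $y,y_1,y_2\in A_{w,u}$ be non-zero and homogeneous.
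\begin{enumerate}[\rm(i)]
\item If $D'y=q^cyD'$, then $c=(w\La_i+u'\La_i,\wt y)-(\beta,\beta)n(y)$.
\item If $E\in A_w$ and $Ey=q^cyE$, then $c=(\beta,\wt y)+(\beta,\beta)n(y)$.
\item Let $P=D'$, or let $P=E$ in case $E\in A_w$. If $y_1$ and $y_2$ both $q$-commute
with $P$, and if $n(y_1)=n(y_2)$ and $y_1^\circ\doteq y_2^\circ$, then
$y_1\doteq y_2$.
\end{enumerate}
\end{lem}
\begin{proof}
For a reduced expression of $u'$ ending in $s_i$ we have $\gamma_{u'}(y)=n(y)\beta$.
Since $2(u'\La_i,\beta)=-(\beta,\beta)$, Lemma~\ref{lem:comm}(ii) gives (i). Since
$n(E)=1$ and $E^\circ=1$, Lemma~\ref{lem:top}(iii) gives (ii).

For (iii), rescale so that $y_1^\circ=y_2^\circ$. The elements $y_1,y_2$ have the same
weight, and hence the same exponent $c$. If $y_1-y_2$ were non-zero, it would have the
same weight and exponent but a smaller value of $n$. This contradicts (i) or (ii).
\end{proof}

\subsection{Determinantial modules}

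\begin{thm}\label{thm:det}
For all $v\le w$ and all dominant $\La$, the minor $D(w\La,v\La)$ is a cluster
monomial of $\Sigma_w$.
\end{thm}
\begin{proof}
We use descending induction on $\ell(v)$. The case $v=w$ is trivial. Otherwise let $k$
be the least index with $v_{\le k}=v_{\le k-1}$. We use \S\ref{ss:root} with
$u=w_{\le k-1}=v_{\le k}$ and $u'=w_{\le k}$, so that $E=E_k$. The root
$v^{-1}\beta=v_{\ge k}^{-1}\al_{i_k}$ is positive, so $v<s_\beta v$. Also
$s_\beta v=w_{\le k}v_{\ge k+1}$ is the product of a subword of
$(i_1,\dots,i_\ell)$, so $s_\beta v\le w$.

Put $X=D(w\La,v\La)\in A_{w,v}\subset A_{w,u}$. By Lemma~\ref{lem:top}(iv),
$X^\circ\doteq D(w\La,s_\beta v\La)$. This is a cluster monomial by induction. By
\eqref{eq:inC} we have $E\in A_{w,v}$, so $X$ $q$-commutes with $E$ by
Lemma~\ref{lem:comm}(i).

Choose $\bs\in\Sigma_w$ in which $E$ is a variable $x_l$, and put
$\xi(a)=-\omega(\be_l,a)$. By \eqref{eq:compat}, Proposition~\ref{prop:freeze} applies,
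with $F\subset\{l\}$. For large $N$, let
\[
X^\circ E^N=y_1+\dots+y_h
\]
be the decomposition into non-zero $\xi$-components, with $y_1$ the lowest. Then
$y_j\in A_w$ and $Ey_j=q^{c_j}y_jE$, where $c_1$ is the largest of the distinct numbers
$c_j$. The number $h$ does not depend on $N$. For $0\le r<h$ we have
\[
\sum_jq^{rc_j}y_j=E^rX^\circ E^{N-r}\in A_{w,u}.
\]
By the Vandermonde determinant, a non-zero multiple of each $y_j$ lies in $A_{w,u}$.
Since $A_{w,u}$ is spanned by part of a basis of $A_w$, we get $y_j\in A_{w,u}$.

By Lemma~\ref{lem:unique}(ii), $n(y_1)>n(y_j)$ for $j>1$. Hence $n(y_1)=N$ and
$y_1^\circ\doteq X^\circ$. The element $XE^{N-n(X)}$ has the same two properties and
$q$-commutes with $E$. Lemma~\ref{lem:unique}(iii) gives
\[
XE^{N-n(X)}\doteq y_1=(X^\circ)_{\min}E^N .
\]
By Proposition~\ref{prop:freeze}(ii), $(X^\circ)_{\min}$ is a Laurent monomial in a
seed of $\Sigma_w$ which contains $E$. So $X$ is a Laurent monomial in that seed. It
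is a cluster monomial by Lemma~\ref{lem:basic}(i).
\end{proof}

\section{Categorification of open Richardson varieties}\label{sec:main}

\subsection{Seeds of $A_{w,v}$}

\begin{df}
Let $u\le w$ be given with a reduced expression. A mutation class $\Sigma$ is
\emph{adapted to $u$} if the following hold.
\begin{enumerate}[\rm(a)]
\item Every seed of $\Sigma$ has $\ell(w)-\ell(u)$ variables and is a subseed of a seed
of $\Sigma_w$.
\item $A_{w,u}=\oU(\Sigma)$.
\item Each $D(w\La_j,u\La_j)$, $j\in I$, is a monomial in the frozen variables, and
every frozen variable occurs in one of them.
\item For every $\bt\in\Sigma_w$ there is a seed of $\Sigma$ in which the
$\Theta_u(x_j(\bt))$ are cluster monomials whose exponents generate the lattice.
\end{enumerate}
\end{df}

By Theorem~\ref{thm:GY}, $\Sigma_w$ is adapted to $\id$. Since $\Theta_u$ is the
identity on $A_{w,u}$, conditions (a), (b) and (d) imply:
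\begin{equation}\label{eq:same}
\parbox{0.8\textwidth}{the cluster monomials of $\Sigma$ are exactly the cluster
monomials of $\Sigma_w$ which lie in $A_{w,u}$.}
\end{equation}

\begin{prop}\label{prop:step}
Let $u<u'=us_i\le w$, and extend the reduced expression of $u$ by $s_i$. If there is a
class $\Sigma$ adapted to $u$, then there is a class adapted to $u'$.
\end{prop}
\begin{proof}
Put $D=D(w\La_i,u\La_i)$ and $D'=D(w\La_i,u'\La_i)$. By Lemma~\ref{lem:top},
\[
n(D)=1,\qquad D^\circ\doteq D',\qquad n(D')=0 .
\]
By Theorem~\ref{thm:det} and \eqref{eq:same}, there is a seed $\bs\in\Sigma$ in which
$D'\doteq x^m$ is a cluster monomial.

\smallskip\noindent
\emph{Step 1: $n$ is the degree in one frozen variable.}
Since $D$ is a frozen monomial and $n$ is additive, exactly one variable $x_p$ of $D$
has $n(x_p)>0$. It occurs once in $D$, and $n(x_p)=1$ and $m_p=0$.

Let $j\in J$ and $n=n(x_j)$. Both $x_j(D')^n$ and $x_j^\circ D^n$ $q$-commute with
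$D'$; for the second element use Lemma~\ref{lem:comm}(i) for $u$ and for $u'$.
Lemma~\ref{lem:unique}(iii) therefore gives
\begin{equation}\label{eq:xj}
x_j^\circ\doteq x_j(D')^nD^{-n}.
\end{equation}
As $x_j^\circ\in\oU(\Sigma)$, its $p$-th exponent $\delta_{jp}-n$ is non-negative. So
$n(x_j)=0$ for $j\ne p$. Also $x_p^\circ$ is a cluster monomial of $\bs$, and
$D'\doteq(Dx_p^{-1})x_p^\circ$.

Let $f\in A_{w,u}$ be non-zero and homogeneous. Write $f=\sum_{r=0}^nh_rx_p^r$, where
the $h_r\in\cT(\bs)$ do not involve $x_p$ and $h_n\ne0$. Take a monomial $z$ in the
$x_j$, $j\ne p$, such that all $zh_r$ are polynomials. Then $zh_r\in A_{w,u'}$.
Applying Lemma~\ref{lem:top}(ii) to $zf$ and to its terms, we get
\begin{equation}\label{eq:lead}
n(f)=n,\qquad f^\circ\doteq h_n(x_p^\circ)^n .
\end{equation}
In particular, $A_{w,u'}$ consists of the elements of $A_{w,u}$ which do not involve
$x_p$.

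\smallskip\noindent
\emph{Step 2: the new seed.}
Lemma~\ref{lem:unique}(i), applied to the variables, gives by linearity
\[
\omega(m,a)=(w\La_i+u'\La_i,\wt x^a)-(\beta,\beta)a_p\qquad(a\in\Z^J).
\]
For $a=b_k$ this reads
\begin{equation}\label{eq:row}
d_km_k=-(\beta,\beta)\,b_{pk}.
\end{equation}
So the non-zero $b_{pk}$ have one sign, and they occur exactly for $k$ in
\[
F=\{k\in\Jex\mid m_k>0\}.
\]
Let $\bs^\circ$ be the subseed obtained by freezing $F$ and deleting $p$, and let
$\Sigma^\circ$ be its mutation class. Mutations outside $F$ commute with this
operation, and they keep $D'$ a monomial. Hence $\Sigma^\circ$ satisfies (a), and
Step 1 applies to every seed reached from $\bs$ by such mutations.

\smallskip\noindent
\emph{Step 3: conditions {\rm(b)--(d)}.}
By Lemma~\ref{lem:basic}(iii),
$\oU(\Sigma^\circ)\subset\oU(\bs^F)\subset A_{w,u}$. Its elements do not involve $x_p$,
so $\oU(\Sigma^\circ)\subset A_{w,u'}$. Conversely, let $f\in A_{w,u'}$. By Step 1,
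$f\in\cU(\Sigma^\circ)$, and $f$ has no negative exponent on $\Jfr$. Its Newton
polytope lies in the hyperplane $a_p=0$, whereas $b_{pk}\ne0$ for $k\in F$. By
Lemma~\ref{lem:basic}(i), $f$ has no negative exponent on $F$. This proves (b).

For $j\ne i$, the minor $D(w\La_j,u'\La_j)=D(w\La_j,u\La_j)$ lies in $A_{w,u'}$, so it
is a frozen monomial without $x_p$. The monomial $D'$ is frozen in $\bs^\circ$. It
involves every $x_k$ with $k\in F$, and every variable of $D$ other than $x_p$. This
proves (c).

By \eqref{eq:row}, Proposition~\ref{prop:freeze} applies to $\xi(a)=-a_p$. In the
notation of Step 1 we have $f_{\min}=h_nx_p^n$. By \eqref{eq:lead}, $f^\circ$ is
obtained from $f_{\min}$ on replacing $x_p$ by $x_p^\circ$, which is a frozen monomial
of $\Sigma^\circ$. Hence, for every $\bt\in\Sigma$, the $x_j(\bt)^\circ$ are Laurent
monomials in one seed of $\Sigma^\circ$, and their exponents generate its lattice.
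They lie in $\oU(\Sigma^\circ)$, so they are cluster monomials. Together with (d) for
$\Sigma$, this proves (d) for $\Sigma^\circ$.
\end{proof}

\subsection{Categories $\cC_{w,v}$ and $\tC_{w,v}$}

Let $v\le w$. Take the reduced expression of $v$ selected by the $v_{\le k}$. By
Proposition~\ref{prop:step}, there is a mutation class $\Sigma_{w,v}$ adapted to $v$.

\begin{thm}\label{thm:main}
Let $R$ be an arbitrary quiver Hecke algebra and let $v\le w$.
\begin{enumerate}[\rm(i)]
\item $K(\cC_{w,v})=\oU(\Sigma_{w,v})$.
\item Every cluster monomial of $\Sigma_{w,v}$ is the class of a real simple module in
$\cC_{w,v}$, and the sequences \eqref{eq:ses} exist in $\cC_{w,v}$. In every seed, the
class of every module in $\cC_{w,v}$ has coefficients in $\Z_{\ge0}[q^{\pm1/2}]$.
\item The frozen variables are the classes of the prime convolution factors of the
$\dM(w\La_i,v\La_i)$, $i\in I$. The classes of the prime convolution factors of the
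$\dM(w_{\le k}\La_{i_k},v_{\le k}\La_{i_k})$, $1\le k\le\ell$, form a cluster.
\item Put $\La=\sum_{vs_i<v}\La_i$ and $D=D(w\La,v\La)$. Then
\[
K(\cC_{w,v})[D^{-1}]=\oA(\Sigma_{w,v})[D^{-1}].
\]
\end{enumerate}
Consequently $K(\tC_{w,v})=\cA(\Sigma_{w,v})=\cU(\Sigma_{w,v})$, and $\tC_{w,v}$ is a
monoidal categorification of this quantum cluster algebra.
\end{thm}
\begin{proof}
Assertion (i) is condition (b). Assertion (ii) follows from (i), condition (a) and
Theorem~\ref{thm:Cw}.

\smallskip\noindent
(iii) Suppose that $[M\circ N]$ is a cluster monomial in a seed of $\Sigma_{w,v}$. Then
$M$ and $N$ are simple, and they lie in $\cC_{w,v}$ by \cite[Lemma 2.2]{KKOP18}. Their
Newton polytopes are points, so their classes are cluster monomials of the same seed.
Thus the prime factors of a cluster monomial are exactly the variables which occur in
it. The first assertion now follows from condition (c).

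By Lemma~\ref{lem:top}(iv), the first $\ell(v_{\le k})$ steps of $\Theta_v$ send
$D(w_{\le k}\La_{i_k},\La_{i_k})$ to $D(w_{\le k}\La_{i_k},v_{\le k}\La_{i_k})$. By
\eqref{eq:inC}, the remaining steps fix this element. By condition (d) for $\bt_w$,
these minors are monomials in one seed. Every variable of that seed occurs, since the
exponents generate the lattice.

\smallskip\noindent
(iv) If $\beta\in\Delta_+\cap v\Delta_-$, then $v$ makes the positive root
$-v^{-1}\beta$ negative. So the support of this root contains some $i$ with $vs_i<v$,
and $(v\La,\beta)<0$. Hence, for non-zero homogeneous $y\in A_w$,
\begin{equation}\label{eq:sign}
(v\La,\gamma_v(y))\le0,\quad\text{with equality if and only if }y\in A_{w,v}.
\end{equation}

By Theorem~\ref{thm:det}, $D\doteq x^m$ in some seed $\bs\in\Sigma_w$. Put
\[
\xi(a)=(w\La+v\La,\wt x^a)-\omega(m,a).
\]
Then $\xi(b_k)=-d_km_k$, so Proposition~\ref{prop:freeze} applies with
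$F=\{k\in\Jex\mid m_k>0\}$. A homogeneous element $y\in\cT(\bs)$ is $\xi$-homogeneous
of degree $r$ exactly when
\[
Dy=q^{(w\La+v\La,\wt y)-r}\,yD .
\]
By Lemma~\ref{lem:comm}(i), $A_{w,v}$ lies in $\xi$-degree $0$. By
Lemma~\ref{lem:comm}(ii) and \eqref{eq:sign}, a non-zero element of $A_w$ of
$\xi$-degree $r$ has $r\ge0$, and it lies in $A_{w,v}$ if $r=0$.

Let $f\in A_w$. By Proposition~\ref{prop:freeze}(i), $f_rD^N\in A_w$ for large $N$.
Therefore $f_r=0$ for $r<0$, and $f_0D^N\in A_{w,v}$. So
\[
\pi\colon A_w\to A_{w,v}[D^{-1}],\qquad \pi(f)=f_0,
\]
is an algebra homomorphism which is the identity on $A_{w,v}$.

Let $z$ be a variable of $\Sigma_w$ with $\pi(z)\ne0$. Then $\pi(z)=z_{\min}$. By
Proposition~\ref{prop:freeze}(ii), this is a Laurent monomial in a seed of $\Sigma_w$
in which $D$ is still a monomial. For large $N$, the element $\pi(z)D^N$ lies in
$A_{w,v}\subset\oU(\Sigma_w)$. By Lemma~\ref{lem:basic}(i) and \eqref{eq:same}, it is a
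cluster monomial of $\Sigma_{w,v}$. Since $A_w$ is generated by the variables of
$\Sigma_w$, we conclude that
\[
A_{w,v}\subset\pi(A_w)\subset\oA(\Sigma_{w,v})[D^{-1}].
\]
The inclusion $\oA(\Sigma_{w,v})\subset A_{w,v}$ follows from (i). This proves (iv).

\smallskip
By condition (c), inverting all the $D(w\La_i,v\La_i)$ is the same as inverting the
frozen variables. The last assertion follows from (i), (ii), (iv) and
Theorem~\ref{thm:loc}(i).
\end{proof}

Let $B$ and $B^-$ be opposite Borel subgroups of the complex Kac--Moody group of $\g$,
with unipotent radicals $N$ and $N^-$. Put $\cR_{w,v}=BwB/B\cap B^-vB/B$.

\begin{cor}\label{cor:geom}
For every symmetrizable $\g$ and all $v\le w$, the ring $\C[\cR_{w,v}]$ is the cluster
algebra of $\Sigma_{w,v}$ at $q=1$, with frozen variables inverted. It is also equal
to the upper cluster algebra.
\end{cor}
\begin{proof}
Specialize $q^{1/2}$ to $1$. We first recall the identification of
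\cite[Theorem 2.12]{Lec16}, which does not need finite type. The ring $\C\otimes A_w$
is the coordinate ring of the affine space $BwB/B$. Its ring of invariants under
$N(v)=N\cap vN^-v^{-1}$ is $\C\otimes A_{w,v}$, by the PBW argument of
\cite[Remarks 2.19, 2.21]{KKOP18}. The minors $D(w\La_i,v\La_i)$ are all non-zero
exactly on $BwB/B\cap vB^-B/B$, and the action map identifies this open set with
$N(v)\times\cR_{w,v}$. Hence $\C[\cR_{w,v}]=\C\otimes K(\tC_{w,v})$.

Clusters remain algebraically independent at $q=1$, because their monomials are
distinct simple classes. So the first assertion follows from Theorem~\ref{thm:main}.

In the same way, the polynomial ring $\C\otimes A_w$ is the classical cluster algebra
of $\Sigma_w$ with frozen variables not inverted. Being factorial, it equals its upper
cluster algebra (\cite[Corollary 1.5]{GLS13b}). Let $f$ lie in the classical upper
cluster algebra of $\Sigma_{w,v}$. We may assume that $f$ has no negative frozen
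exponent. Choose $\bs\in\Sigma_w$ which has a seed of $\Sigma_{w,v}$ as a subseed. The
classical form of \eqref{eq:star} (\cite[Corollary 1.9]{BFZ05}) gives
$f\in\C\otimes A_w$, as in Lemma~\ref{lem:basic}(iii). Define $\xi$ and $\pi$ by means
of $\bs$. The variables of the subseed have $\xi$-degree $0$, so $f$ is fixed by the
specialization of $\pi$. Hence $f\in\C\otimes K(\tC_{w,v})$.
\end{proof}

\section{Type $D_4$}\label{sec:D4}

Let $\g$ be of type $D_4$, with $I=\{0,1,2,3\}$ and trivalent vertex $0$. The highest
root is $\theta=2\al_0+\al_1+\al_2+\al_3=\La_0$. Put
\[
v=s_1s_2s_3,\qquad w=s_\theta=s_0\,v\,s_0\,v\,s_0 .
\]
Then $v\le w$ and $wv=-1$, so
\[
\Delta_+\cap w\Delta_+=\Delta_+\cap v\Delta_-=\{\al_1,\al_2,\al_3\}.
\]
A \emph{word} of a module $M$ is a sequence $\nu$ with $e(\nu)M\ne0$. By
\eqref{eq:member} and its analogue for $\cC_w$, a module of non-zero weight lies in
$\cC_{w,v}$ if and only if all its words begin and end with $0$. We ignore grading
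shifts in this section.

Let $Z$ have a basis $z_\nu$ indexed by the six words $\nu=(0,a,b,c,0)$ with
$\{a,b,c\}=\{1,2,3\}$. For distinct $a,b\in\{1,2,3\}$, the parameter $Q_{a,b}$ of $R$
is a non-zero constant. Choose scalars with $\kappa_{a,b}\kappa_{b,a}=Q_{a,b}$. Let
the polynomial generators of $R(\theta)$ and the generators $\tau_1,\tau_4$ act by
zero, and put
\[
\tau_kz_\nu=\kappa_{\nu_k,\nu_{k+1}}z_{s_k\nu}\qquad(k=2,3).
\]
The defining relations hold, because $Q_{0,a}(0,0)=0$ and no word has equal letters at
distance $1$ or $2$. So $Z$ is a simple module in $\cC_{w,v}$.

For any module in $\cC_{w,v}$ of weight $-\theta$, the operators $\tau_2$ and $\tau_3$
identify the six word spaces. Its character is thus a multiple of that of $Z$.
Characters of simple modules are linearly independent, so $Z$ is the only simple module
of this weight in $\cC_{w,v}$.

Non-real elements of the upper global basis in type $D_4$ were found by Leclerc
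(\cite{Lec03}). We give a direct argument for $Z$, valid over every field.

\begin{lem}\label{lem:Z}
The module $Z$ is not real.
\end{lem}
\begin{proof}
Let $L$ be the simple $R(\al_0)$-module, and put
\[
Y=\dM(\al_0,\theta),\qquad Y'=\dM(-\theta,-\al_0),\qquad C=\dM(-\theta,\theta).
\]
Characters of these modules are read off from the adjoint representation $V(\theta)$.
The words of $Y$ are the $(a,b,c,0)$, and those of $Y'$ are the $(0,a,b,c)$, each with
multiplicity one. Hence $Z$ has restrictions $L\otimes Y$ and $Y'\otimes L$, and there
are epimorphisms
\[
L\circ Y\epito Z,\qquad Y'\circ L\epito Z .
\]
Let $H$ and $H'$ be their kernels.

We have $\dM(-\al_0,\al_0)\simeq L\circ L$. By \eqref{eq:resD}, the restriction
$\Res_{\theta-\al_0,\,2\al_0,\,\theta-\al_0}C$ is the absolutely simple module
$Y'\otimes(L\circ L)\otimes Y$. So, up to a scalar, there is exactly one non-zero
homomorphism
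\[
\phi\colon Y'\circ L\circ L\circ Y\to C .
\]
By \eqref{eq:epi} and this uniqueness, $\phi$ factors through
$Y'\circ\dM(-\al_0,\theta)$. No word of $Y$ begins with $0$, so $L\circ L\circ Y$ has a
simple head (\cite[Lemma 3.7]{KL09}). Its epimorphism onto $\dM(-\al_0,\theta)$
therefore factors through the non-zero quotient $L\circ Z$. Thus $\phi$ kills
$Y'\circ L\circ H$.

The same argument on the other side, with $\dM(-\theta,\al_0)\circ Y$, shows that
$\phi$ kills $H'\circ L\circ Y$. Hence $\phi$ induces an epimorphism
$Z\circ Z\epito C$. The module $Z\circ Z$ has a word ending in $(0,0)$. The module $C$
has none, since $\theta-2\al_0$ is not a weight of $V(\theta)$. So $Z\circ Z$ is not
simple.
\end{proof}

\begin{thm}\label{thm:D4}
For the above pair $v\le w$, the class $[Z]$ does not lie in the subalgebra of
$K(\cC_{w,v})$ generated by the classes of real simple modules. Hence $\cC_{w,v}$ is
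not a monoidal categorification of any quantum cluster algebra, and
\[
\oA(\Sigma_{w,v})\subsetneq K(\cC_{w,v})=\oU(\Sigma_{w,v}).
\]
\end{thm}
\begin{proof}
A non-empty word which begins and ends with $0$ is either $(0)$ or contains the letter
$0$ at least twice. The coefficient of $\al_0$ in $\theta$ is $2$, and
$\theta\ne2\al_0$. So no convolution of two or more simple modules of non-zero weights
in $\cC_{w,v}$ has weight $-\theta$. By Lemma~\ref{lem:Z}, there is no real simple
module of this weight in $\cC_{w,v}$ either. The subalgebra in question is therefore
zero in weight $-\theta$.
\end{proof}

The cluster algebra of \cite{KKOP26} is generated by classes of real simple modules in
$\cC_{w,v}$, and its upper cluster algebra contains $K(\cC_{w,v})$. Thus
Theorem~\ref{thm:D4} disproves the conjecture made there that the two algebras
coincide.

\end{document}
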